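\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{mathptmx}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{xspace}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ocg}{{\sc ocg}\xspace}
\newcommand{\opt}{{\text{\sc opt}}}
\newcommand{\pr}{{\mathbb{P}}}
\newcommand{\ex}{{\mathbb{E}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\F}{{\mathbb{F}}}
\newcommand{\cF}{{\mathcal{F}}}
\newcommand{\cG}{{\mathcal{G}}}
\newcommand{\ind}{{\mathbf{1}}}
\DeclareMathOperator{\avg}{Avg}
\DeclareMathOperator{\ent}{Ent}

\title{Nearly Tight Bounds for Online Covering with\\ Arbitrary Convex Objectives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine, up to a subpolynomial factor, the competitive ratio of online
covering with an arbitrary convex non-decreasing objective. Azar, Cohen and
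Panigrahi (2014) posed the problem in this generality, but their analysis needs
the gradient of the objective to be monotone. The later polylogarithmic bounds
(Azar {\em et al.}, FOCS 2016; Kesselheim {\em et al.}, STOC 2024 and 2026) need
either this hypothesis or a norm with special structure.

For every convex non-decreasing function of $m$ variables that grows no faster
than degree $\beta$, we give a deterministic algorithm with competitive ratio
$\big(\sqrt m\, e^{-\Omega(\sqrt{\log m})}\big)^\beta$. We also show that no
algorithm, even a randomized one, beats
$\big(\sqrt m\, e^{-O(\sqrt{\log m\log\log m})}\big)^\beta$, already for smooth
objectives and $\{0,1\}$ constraints. In particular, the optimal ratio for
general monotone norms is $m^{1/2-o(1)}$, and yet it is smaller than $\sqrt m$
by more than any power of $\log m$. The upper bound rests on a new maximal
inequality for vector martingales. The lower bound compresses a nested tree
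instance by polynomial fingerprints.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Many online problems in resource allocation, scheduling and network design ask
for a growing solution to covering constraints that are revealed one at a time.
When the cost is linear, the fractional problem has a logarithmic competitive
ratio~\cite{AAABN09,BN09}. Azar, Cohen and Panigrahi~\cite{ACP14} proposed to
allow any convex non-decreasing cost. Since then, polylogarithmic ratios have
been obtained for a growing list of objectives, each with some structure beyond
convexity. In this paper, we consider the problem with no such structure, and
prove upper and lower bounds that nearly match.

\medskip
\noindent
\textbf{Online Covering with General objectives}~(\ocg):
A convex, non-decreasing function $f:\R^m_+\to\R_+$ is given offline.
Constraints $\langle c_j,x\rangle\ge 1$, with $c_j\in\R^m_+\setminus\{0\}$,
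arrive online. The algorithm maintains a vector $x\in\R^m_+$, whose coordinates
it may only increase, and must satisfy each constraint on arrival. Its cost
$f(x)$ is compared with the minimum cost $\opt$ of a vector satisfying all the
constraints. We write $d$ for the largest number of non-zero entries in a
constraint. For $\beta\ge1$, we say that $f$ has {\em growth $\beta$} if
\begin{equation}
\label{eq:growth}
 f(\eta x)\le \eta^\beta f(x)\qquad\text{for all } x\in\R_+^m \text{ and } \eta\ge1 .
\end{equation}
For differentiable $f$, this is equivalent to
$\langle x,\nabla f(x)\rangle\le\beta f(x)$, so $\beta$ is the convexity
parameter of~\cite{ACP14}. We do not assume differentiability. Two special cases
are worth keeping in mind.
\begin{itemize}
\item \textbf{Monotone gradients.} Here, $\nabla f(x)\le\nabla f(y)$ whenever
$x\le y$. Linear functions and sums of powers of non-negative linear forms are
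examples. The competitive ratio is $O(\beta\log d)^\beta$~\cite{ABC16}.
\item \textbf{Monotone norms.} A norm on $\R^m$ is {\em monotone} if
$\|x\|\le\|y\|$ whenever $|x_i|\le|y_i|$ for all $i$. Norms have growth $1$, but
in general their gradients are not monotone. This case includes online mixed
packing and covering~\cite{ABFP13} with any number of packing constraints.
\end{itemize}

\subsection{Our Results}

\textbf{The \ocg problem.}
Our algorithm needs no hypothesis other than~\eqref{eq:growth}. Its guarantee
does not depend on the entries or the number of the constraints.

\begin{theorem}
\label{thm:upper}
There are absolute constants $c,c'>0$ such that, for every convex non-decreasing
$f$ with growth $\beta$, there is a deterministic online algorithm for \ocg with
competitive ratio at most
\[
 \left(c'\sqrt m\; e^{-c\sqrt{\ln m}}\right)^{\beta}.
\]
\end{theorem}

\noindent
For comparison, John's theorem approximates a monotone norm within $\sqrt m$ by
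a weighted $\ell_2$ norm, and so~\cite{ABC16} yields a ratio of
$O(\sqrt m\log d)$ for norms. Theorem~\ref{thm:upper} gains more than any power
of $\log m$ over this. Our second result shows that little more can be gained.

\begin{theorem}
\label{thm:lower}
There is an absolute constant $c''$ such that, for all large $m$ and all
$\beta\ge1$, there is a smooth convex non-decreasing $f$ with growth $\beta$ for
which every randomized online algorithm for \ocg has competitive ratio at least
\[
 \left(\sqrt m\; e^{-c''\sqrt{\ln m\,\ln\ln m}}\right)^{\beta},
\]
even for $\{0,1\}$ constraints and an oblivious adversary. The bound with
$\beta=1$ also holds for a monotone norm. Moreover, for every fixed
$\epsilon>0$, a lower bound of $m^{(1/2-\epsilon)\beta}$ holds for all large $m$
with $d$ bounded in terms of $\epsilon$ alone.
\end{theorem}

\begin{corollary}
\label{cor:main}
The optimal competitive ratio for \ocg over all objectives with growth $\beta$,
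deterministic or randomized, is
$\big(\sqrt m\cdot\exp(-(\ln m)^{1/2+o(1)})\big)^\beta$, uniformly in $\beta\ge1$.
\end{corollary}

\noindent
Nagarajan and Shen~\cite{NS17} asked which norms, beyond sums of $\ell_q$ norms,
admit good online covering algorithms (see also~\cite{KMS24}).
Theorem~\ref{thm:lower} shows that general monotone norms do not. The hard
instances are also instances of online load balancing with unit jobs, so the
same lower bound holds for that problem, fractional or integral, under a general
monotone norm of the $m$ machine loads.

Theorem~1 of~\cite{ACP14} states a logarithmic ratio for all differentiable
convex non-decreasing objectives with growth $1$. Its proof uses that
$\partial f/\partial x_i$ does not decrease when the other coordinates increase.
This does not follow from convexity, and the conference version~\cite{ABC16}
makes it a hypothesis. We check at the end of Section~\ref{sec:lower} that the
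statement is false without it. Corollary~\ref{cor:main} gives the bound that
holds in the original generality.

\medskip
\noindent
\textbf{A maximal inequality.}
Throughout, martingales have finite length and are defined on finite probability
spaces in which every point has positive probability. For a martingale
$X_0,\dots,X_T$ in $\R^m$, let $X^*=X_0\vee\dots\vee X_T$, where $\vee$ is the
coordinatewise maximum. Define
\[
 M_m=\sup\ \ex\|X^*\|,
\]
where the supremum is over all monotone norms on $\R^m$ and all martingales in
$\R^m_+$ with $\|X_T\|\le1$ everywhere. Clearly $1\le M_m\le m$, and $M_m$ is
non-decreasing in $m$.

\begin{theorem}
\label{thm:maximal}
As $m\to\infty$, we have
$\sqrt m\, e^{-O(\sqrt{\log m\log\log m})}\le M_m\le \sqrt m\, e^{-\Omega(\sqrt{\log m})}$.
\end{theorem}

\noindent
{\bf Note:} Our upper and lower bounds differ by a factor of
$\sqrt{\log\log m}$ in the exponent of the lower order term, and we have not
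been able to close this gap. Theorem~\ref{thm:upper} concerns the competitive
ratio only: we do not claim a polynomial time implementation. For the structured
objectives studied earlier, the known polylogarithmic bounds remain the ones to
use.

\subsection{Our Techniques}

Kesselheim, Molinaro, Patton and Singla~\cite{KMPS26} recently reduced online
fractional set cover with a norm objective, by a minimax argument, to bounding
the running maximum of a vector martingale. We use their idea in a direct form.
The extremal function of the maximal inequality serves as a potential, as in
Burkholder's method~\cite{Bur84} and its use in online learning~\cite{FRS18};
this route is suggested in~\cite{KMPS26}. Each new constraint is answered by a
fixed point that keeps the potential from increasing. Applying this to the
sublevel sets of $f$ gives a ratio of $(8M_m)^\beta$.

The main work for the upper bound is to estimate $M_m$. After discretization, a
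martingale that nearly attains $\sqrt m$ produces a stream of about $\sqrt m$
coordinates and two random sets $A$ and $B$. Each coordinate, when it appears,
has a fair chance of ending up in $A$ and a fair chance of ending up in $B$.
Nevertheless, the set $A$ of any outcome nearly misses the set $B$ of any other
outcome. We show that such a stream must be short. If it is long, there is a time
scale on which little is learned about the fate of a typical coordinate. We
sample several coordinates of the stream at that scale and draw two outcomes
independently, conditioned on the sample. Their sets $A$ and $B$ then intersect
too much. The choice of scale is similar in spirit to Tao's entropy decrement
argument~\cite{Tao16}.

For the lower bound, we place a random bit on every node of a $K$-ary tree of
depth $L$ and issue one constraint per leaf. The right way to satisfy it depends
on the $L$ bits above the leaf, which are not yet revealed. Nesting a tree
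instance in this way, so that the gains multiply, is an idea we take from the
work of Bourgain~\cite{Bou83} and Qiu~\cite{Qiu12} on martingale inequalities in
iterated $L_p(L_q)$ spaces. Used directly, it needs a variable for each history
of about $KL$ bits and gives only a small exponent. We replace the history by a
label of fewer than $L\log_2K$ bits, using two rounds of polynomial
fingerprinting (a standard tool, see~\cite{MR95}). The key point is that the
evaluation points are read off the position of the leaf itself, so no extra
variables are spent on them.

\subsection{Previous Work}

Online covering with linear costs goes back to~\cite{AAABN09,BN09}, and the
ratio $O(\log d)$ is due to Gupta and Nagarajan~\cite{GN14}. Offline packing
constraints were added in~\cite{ABFP13}, together with a polylogarithmic lower
bound on a binary tree that was extended to $\ell_p$ norms in~\cite{ACP14}. The
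paper~\cite{ABC16} merges~\cite{ACP14} with two concurrent works and treats
objectives with monotone gradients.

Without monotone gradients, Nagarajan and Shen~\cite{NS17} obtained a
logarithmic ratio for sums of $\ell_q$ norms. Kesselheim, Molinaro and
Singla~\cite{KMS24} obtained $O(\log^2m\log d)$ for symmetric norms, and
integral algorithms for such objectives appear in~\cite{KMPS25}. The work closest
to ours is~\cite{KMPS26}. It gives a ratio of $O(C\log d)$ for fractional set
cover under any norm that satisfies a maximal inequality with constant $C$, and
shows that $C=O(1)$ for Orlicz and Lov\'asz extension norms and $C=O(\log m)$ for
symmetric norms. Theorem~\ref{thm:maximal} describes the worst case of such
inequalities over all monotone norms. We are not aware of an earlier
$o(\sqrt m)$ upper bound for general monotone norms, or of an earlier polynomial
lower bound stated for \ocg.

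\medskip
\noindent
{\bf Roadmap.} Section~\ref{sec:alg} gives an algorithm with ratio
$(8M_m)^\beta$. Section~\ref{sec:maximal} bounds $M_m$ from above, which
completes the proof of Theorem~\ref{thm:upper}. Section~\ref{sec:lower} proves
Theorem~\ref{thm:lower} and the lower bound in Theorem~\ref{thm:maximal}.

\section{Algorithm for the \ocg problem}
\label{sec:alg}

\subsection{Description of the Algorithm}

\noindent
{\bf Pre-processing.}
Call variable $i$ {\em free} if $f(\theta e_i)$ is bounded for $\theta\ge0$. In
this case, convexity and~\eqref{eq:growth} give, for $0<\epsilon<1$,
\[
 f(x)\le f(x+\theta e_i)\le(1-\epsilon)^{1-\beta}f(x)+\epsilon f(\theta e_i/\epsilon).
\]
Letting $\epsilon\to0$, we see that $f$ does not depend on $x_i$. A constraint
that contains a free variable can thus be satisfied at no cost, both online and
offline. We discard these variables and constraints, and assume from now on that
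no variable is free.

The function $f$ is continuous. Indeed, every $x'\ge0$ close enough to $x$ lies
between $(1-\epsilon)x$ and $x+\epsilon\ind$, so that
$(1-\epsilon)^\beta f(x)\le f(x')\le(1-\epsilon)f(x)+\epsilon f(x+\ind)$. Since
no variable is free, the sets $D_\lambda=\{x\ge0: f(x)\le\lambda\}$ are compact,
and~\eqref{eq:growth} implies that $f(x)>0$ for $x\ne0$. Hence, from the first
constraint on, the optimum is attained and positive. For $\lambda>f(0)$, the set
$D_\lambda$ is convex, is closed under decreasing coordinates, and contains a
neighborhood of $0$ in $\R^m_+$. Therefore,
\[
 \|x\|_{(\lambda)}=\inf\{\theta>0:\ (|x_1|,\dots,|x_m|)/\theta\in D_\lambda\}
\]
is a monotone norm, whose unit ball meets $\R^m_+$ in $D_\lambda$.

\medskip
\noindent
{\bf A subroutine for one norm.}
Fix a monotone norm, and suppose that the constraints have a non-negative
solution of norm at most $1$. Let $U=\{y\in\R^m:\|y\|<2\}$. For $z\in\R_+^m$ and
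$y\in U$, define
\[
 V(z,y)=\sup\big\{\ex\|z\vee X^*\| :\ (X_t) \text{ is a martingale with values in $U$ and } X_0=y\big\}.
\]
Let $Q_j$ be the set of $y\ge0$ with $\|y\|\le1$ that satisfy the first $j$
constraints. The subroutine starts with $z_0=0$. When constraint $j$ arrives, it
chooses $y_j\in Q_j$ such that
\begin{equation}
\label{eq:fixed}
 V(z_{j-1}\vee y_j,\,y_j)=\max_{y\in Q_j}V(z_{j-1}\vee y_j,\,y),
\end{equation}
and moves to $z_j=z_{j-1}\vee y_j$. We show below that $y_j$ exists.

\medskip
\noindent
{\bf Phases.}
The algorithm runs in phases. Let $o_k$ be the optimum of all the constraints up
to and including the first one of phase $k$, and let $\lambda_k=2^\beta o_k$.
Note that $\lambda_k>f(0)$. The first constraint that raises the optimum above
$\lambda_k$ starts phase $k+1$. The constraints of phase $k$ are given to a fresh
copy of the subroutine with the norm $\|\cdot\|_{(\lambda_k)}$. The algorithm
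maintains the coordinatewise maximum of the solutions of all the copies.

\subsection{Analysis of the Algorithm}

We begin with the properties of the potential.

\begin{lemma}
\label{lma:V}
For all $z\in\R^m_+$ and $y\in U$, we have $\|z\|\le V(z,y)\le\|z\|+2M_m$ and
$V(z\vee y,y)=V(z,y)$. Moreover, $V$ is concave in $y$ and jointly continuous.
\end{lemma}
\begin{proof}
The lower bound follows from $z\vee X^*\ge z\ge0$, and the identity from
$X^*\ge X_0=y$. For the upper bound, let $|X_T|$ be the vector of absolute values
and let $\cF_t$ be the filtration. The martingale $X'_t=\ex[\,|X_T|\mid\cF_t]$ is
non-negative, dominates $X_t$, and ends with norm less than $2$. Since
$0\le z\vee X^*\le z+(X')^*$, the bound follows.

Next, let $y=\theta y'+(1-\theta)y''$ with $y',y''\in U$ and $0<\theta<1$. Start a
martingale at $y$, move to $y'$ with probability $\theta$ and to $y''$ otherwise,
and continue with a nearly optimal martingale from that point. Including $y$ in
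the maximum cannot decrease the norm, so
$V(z,y)\ge\theta V(z,y')+(1-\theta)V(z,y'')$.

A finite concave function on an open convex set is continuous. Also,
$|V(z,y)-V(z',y)|\le\|z-z'\|$, because each coordinate of $z\vee X^*-z'\vee X^*$
is at most the corresponding coordinate of $z-z'$ in absolute value. Together,
these facts give joint continuity.
\end{proof}

\begin{lemma}
\label{lma:sub}
The subroutine is well defined, satisfies every constraint on arrival, and
maintains $\|z_j\|\le2M_m$.
\end{lemma}
\begin{proof}
The set $Q_j\subset U$ is non-empty, compact and convex. Map each $y'\in Q_j$ to
the set of maximizers of $V(z_{j-1}\vee y',\cdot)$ over $Q_j$. By
Lemma~\ref{lma:V}, this map has non-empty convex values and a closed graph.
Kakutani's theorem~\cite{Kak41} states that such a map has a fixed point, which
is a solution $y_j$ of~\eqref{eq:fixed}. As $z_j\ge y_j$, constraint $j$ is
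satisfied.

Let $\Phi_j=\max_{y\in Q_j}V(z_j,y)$. Using~\eqref{eq:fixed}, then
Lemma~\ref{lma:V}, and then $y_j\in Q_j\subseteq Q_{j-1}$, we get
\[
 \Phi_j=V(z_{j-1}\vee y_j,y_j)=V(z_{j-1},y_j)\le\Phi_{j-1}.
\]
Hence $\|z_j\|\le\Phi_j\le\Phi_0\le2M_m$.
\end{proof}

It remains to add up the phases.

\begin{lemma}
\label{lma:phases}
The solution $x$ of the algorithm satisfies $f(x)\le(8M_m)^\beta\,\opt$.
\end{lemma}
\begin{proof}
Let $\ell$ be the current phase. Since $o_{k+1}>\lambda_k$, we have
$\lambda_{k+1}>2^\beta\lambda_k$. If $k\le\ell$ and $y\in D_{\lambda_k}$, then
$f(2^{\ell-k}y)\le2^{\beta(\ell-k)}\lambda_k\le\lambda_\ell$. This means that
$\|\cdot\|_{(\lambda_\ell)}\le2^{k-\ell}\|\cdot\|_{(\lambda_k)}$. The vector $x$
is at most the sum of the solutions of the phases, so Lemma~\ref{lma:sub} gives
\[
 \|x\|_{(\lambda_\ell)}\le\sum_{k\le\ell}2^{k-\ell}\cdot2M_m\le4M_m .
\]
By~\eqref{eq:growth},
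$f(x)\le(4M_m)^\beta\lambda_\ell=(8M_m)^\beta o_\ell\le(8M_m)^\beta\opt$.
\end{proof}

\section{A Maximal Inequality for Monotone Norms}
\label{sec:maximal}

We now prove the upper bound in Theorem~\ref{thm:maximal}. Entropy $\ent$,
mutual information and relative entropy $D$ are taken with natural logarithms,
and a finite $\sigma$-field is identified with the random variable that names
its atom. We use Pinsker's inequality~\cite{CT06}: any two distributions
$\mu,\mu'$ on a finite set satisfy
$\sum_\omega|\mu'(\omega)-\mu(\omega)|\le\sqrt{2D(\mu'\|\mu)}$. In particular,
the means of a $[0,1]$-valued function under $\mu$ and $\mu'$ differ by at most
$\sqrt{D(\mu'\|\mu)/2}$.

\subsection{Streams with small intersections}

In the next lemma, $h_1,h_2,\dots$ is a stream of coordinates, and the value $0$
means that the stream has ended. One may think of $a_n$ and $b_n$ as the
indicators that $h_n$ ends up in $A$ and in $B$.

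\begin{lemma}
\label{lma:stream}
Let $0<\delta\le1/2$ and $s\ge1$, and let $\cG_1\subseteq\cG_2\subseteq\cdots$ be
a filtration on a finite probability space. For $n\ge1$, let
$h_n\in\{0,1,\dots,m\}$ be $\cG_n$-measurable, with $h_{n+1}=0$ whenever $h_n=0$.
Let $a_n,b_n$ be $[0,1]$-valued random variables with
$\ex[a_n\mid\cG_n]=\ex[b_n\mid\cG_n]=\delta$. Suppose that
\begin{equation}
\label{eq:hits}
 \sum_{n}\ind\{h_n(\omega)=h_n(\omega')\ne0\}\;a_n(\omega)\,b_n(\omega')\le s
 \qquad\text{for all outcomes }\omega,\omega'.
\end{equation}
Then the expected number of $n$ with $h_n\neq0$ is at most $2N$, where
$N=(kr)^J$ and
\[
 k=\left\lceil \frac{17s}{\delta^2}\right\rceil,\qquad
 r=\left\lceil \frac{512\,k\ln(m+1)}{\delta^2}\right\rceil,\qquad
 J=\left\lceil 2048\ln\frac1\delta\right\rceil .
\]
\end{lemma}
\begin{proof}
It suffices to prove that $\pr[h_N\ne0]\le1/2$. Indeed, the hypotheses are
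preserved if we condition on an atom of $\cG_{iN}$ and drop the first $iN$ terms.
So we obtain $\pr[h_{iN}\ne0]\le2^{-i}$ for all $i\ge1$, and the expected length
is at most $N\sum_{i\ge0}2^{-i}=2N$. Suppose then that $\pr[h_N\ne0]>1/2$, which
implies $\pr[h_n\ne0]>1/2$ for all $n\le N$.

\medskip
\noindent
{\em The sample.}
Let $W_j=(kr)^j$. We make the following choices, each uniformly at random and
independently of the outcome $\omega$. Choose a scale $j\in\{0,\dots,J-1\}$.
Partition $\{1,\dots,N\}$ into intervals of length $W_{j+1}$ and choose one of
them. Cut it into intervals $I_1,\dots,I_k$ of length $rW_j$, and choose
$n_1\in I_1,\dots,n_k\in I_k$ independently. Finally, choose
$l\in\{1,\dots,k\}$ and put $n=n_l$. We write $\avg$ for the average over these
choices, and keep $\ex$ and $\pr$ for $\omega$. Note that $n$ is uniform on
$\{1,\dots,N\}$ and independent of $j$. Define
\[
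 Z=(h_{n_1},\dots,h_{n_k}),\qquad \bar a=\ex[a_n\mid Z],\qquad \bar b=\ex[b_n\mid Z].
\]
For fixed $n_1,\dots,n_k$, draw $Z$, and then draw $\omega$ and $\omega'$
independently from the conditional distribution given $Z$. The two outcomes agree
on $h_{n_1},\dots,h_{n_k}$. Taking the expectation of these $k$ terms
of~\eqref{eq:hits}, we obtain
\begin{equation}
\label{eq:small}
 \avg\,\ex\big[\ind\{h_n\ne0\}\,\bar a\,\bar b\big]\le\frac sk\le\frac{\delta^2}{17}.
\end{equation}
We will contradict this by showing that $\bar a$ and $\bar b$ are typically close
to $\delta$.

Let $H$ be $Z$ with its $l$th entry removed, and let
$a_n^{(j)}=\ex[a_n\mid\cG_{n+W_j}]$. The variable $Z$ is determined by $\cG_n$
and $H$, and both of these are determined by $\cG_{n+W_{j+1}}$. By Jensen's
inequality and the triangle inequality,
\begin{equation}
\label{eq:split}
 \ex|\bar a-\delta|
 \le\ex\Big|\ex\big[a_n^{(j+1)}\mid\cG_n,H\big]-\delta\Big|
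 \le\ex\big|a_n^{(j+1)}-a_n^{(j)}\big|
   +\ex\Big|\ex\big[a_n^{(j)}\mid\cG_n,H\big]-\delta\Big| .
\end{equation}

\noindent
{\em The first term.}
Fix $n$. The functions $g_j=a_n^{(j)}/\delta$, for $0\le j\le J$, are probability
densities bounded by $1/\delta$. Hence $E_j=\ex[g_j\ln g_j]$ lies in
$[0,\ln(1/\delta)]$. Since $g_j=\ex[g_{j+1}\mid\cG_{n+W_j}]$, the relative
entropy of $g_{j+1}$ with respect to $g_j$ equals $E_{j+1}-E_j$. By Pinsker's
inequality, the first term is at most $\delta\sqrt{2(E_{j+1}-E_j)}$. The
differences telescope, so by concavity of the square root the average of this
term over $j$ is at most
\[
 \delta\sqrt{2\ln(1/\delta)/J}\le\delta/32 .
\]

\noindent
{\em The second term.}
The variable $a_n^{(j)}$ is $[0,1]$-valued and $\cG_{n+W_j}$-measurable, and its
conditional mean given $\cG_n$ is $\delta$. Apply Pinsker's inequality to the
distribution of $\cG_{n+W_j}$ given $(\cG_n,H)$ and its distribution given
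$\cG_n$, and average. This bounds the second term by $\sqrt{\Delta_n/2}$, where
$\Delta_n$ is the conditional mutual information
\[
 \Delta_n=I(H;\cG_{n+W_j}\mid\cG_n)=\ent(H\mid\cG_n)-\ent(H\mid\cG_{n+W_j}).
\]
Now fix all the choices except $n=n_l$. Then $H$ is a fixed random variable, and
$\ent(H\mid\cG_n)$ is a non-increasing function of $n$ with values in
$[0,k\ln(m+1)]$. Telescoping along each residue class modulo $W_j$ gives
$\sum_{n\in I_l}\Delta_n\le W_j\,k\ln(m+1)$. As $|I_l|=rW_j$, the average of the
second term is at most
\[
 \sqrt{k\ln(m+1)/(2r)}\le\delta/32 .
\]

Thus~\eqref{eq:split} gives $\avg\,\ex|\bar a-\delta|\le\delta/16$, and Markov's
inequality gives $\avg\,\pr[\bar a<\delta/2]\le1/8$. The same holds for $\bar b$.
Therefore,
\[
 \avg\,\ex\big[\ind\{h_n\ne0\}\,\bar a\,\bar b\big]
 \ge\frac{\delta^2}{4}\left(\frac12-\frac18-\frac18\right)=\frac{\delta^2}{16},
\]
which contradicts~\eqref{eq:small}.
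\end{proof}

\subsection{From martingales to streams}

Fix a monotone norm and a non-negative martingale $X_0,\dots,X_T$ with filtration
$(\cF_t)$. Write $X=X_T$ and assume $\|X\|\le1$. By rescaling the coordinates, we
may assume that $\|e_i\|=1$ for all $i$. By duality and monotonicity, there is an
$\cF_T$-measurable vector $Y\ge0$ of dual norm at most $1$ with
$\langle Y,X^*\rangle=\|X^*\|$. The entries of $X$, $X^*$ and $Y$ lie in $[0,1]$,
and
\begin{equation}
\label{eq:pairs}
 \langle X(\omega),Y(\omega')\rangle\le1\qquad\text{for all outcomes }\omega,\omega'.
\end{equation}

Let $\Theta=\{2^{-i}:0\le i\le\lceil\log_2m\rceil\}$. For
$\xi,\eta,p,q\in\Theta$, define the random sets $A=\{i:X_i\ge\xi\}$ and
$B=\{i:Y_i\ge\eta\}$, the stopping times
\[
 \tau_i=\min\{t:\pr[i\in A\mid\cF_t]\ge p\}\qquad(\tau_i=\infty\text{ if there is no such }t),
\]
and the set of {\em candidates}
\[
 \Gamma=\{i:\ \tau_i<\infty\text{ and }\pr[i\in B\mid\cF_{\tau_i}]\ge q\}.
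\]
We put $G(\xi,\eta,p,q)=\xi\eta pq\,\ex|\Gamma|$.

\begin{lemma}
\label{lma:dyadic}
We have $\ex\|X^*\|\le85+16\sum_{\xi,\eta,p,q\in\Theta}G(\xi,\eta,p,q)$.
\end{lemma}
\begin{proof}
Every $u\in[0,1]$ satisfies
$u\le\frac1m+2\sum_{\theta\in\Theta}\theta\,\ind\{u\ge\theta\}$. We apply this
four times: to $Y_i$, to $X_i$, to $\max_t\pr[i\in A\mid\cF_t]$, and to
$\pr[i\in B\mid\cF_{\tau_i}]$. The results are
\begin{align*}
 \langle Y,X^*\rangle&\le1+2\sum_\eta\eta\sum_{i\in B}X_i^*,&
 X_i^*&\le\frac1m+2\sum_\xi\xi\max_t\pr[i\in A\mid\cF_t],\\
 \max_t\pr[i\in A\mid\cF_t]&\le\frac1m+2\sum_pp\,\ind\{\tau_i<\infty\},&
 \pr[i\in B,\ \tau_i<\infty]&\le\frac1m+2\sum_qq\,\pr[i\in\Gamma].
\end{align*}
Substitute each bound into the previous one, taking expectations before the last
step. Since $\sum_{\theta\in\Theta}\theta\le2$, the additive terms contribute at
most $1+4+16+64=85$.
\end{proof}

\begin{lemma}
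\label{lma:G}
Let $\Lambda=\exp(\sqrt{\ln m}/1000)$. If $m$ exceeds an absolute constant, then
$G(\xi,\eta,p,q)\le\sqrt m/\Lambda$ for all $\xi,\eta,p,q\in\Theta$.
\end{lemma}
\begin{proof}
Let $\nu=\ex|\Gamma|$ and $s_0=1/(\xi\eta)\ge1$, so that $G=pq\nu/s_0$.
By~\eqref{eq:pairs}, we have $|A(\omega)\cap B(\omega')|\le s_0$ for all
$\omega,\omega'$. The event $i\in\Gamma$ is determined at time $\tau_i$, and
hence $\pr[i\in A]\ge p\,\pr[i\in\Gamma]$ and $\pr[i\in B]\ge q\,\pr[i\in\Gamma]$.
Taking $\omega$ and $\omega'$ independent and using the Cauchy--Schwarz
inequality,
\[
 s_0\ge\sum_i\pr[i\in A]\,\pr[i\in B]\ge pq\sum_i\pr[i\in\Gamma]^2\ge\frac{pq\nu^2}{m}.
\]
Consequently, $G^2\le m\,pq/s_0$. Suppose that $G>\sqrt m/\Lambda$. Then
\begin{equation}
\label{eq:tight}
 p,q\ge\Lambda^{-2},\qquad s_0\le\Lambda^2,\qquad \nu\ge G>\sqrt m/\Lambda .
\end{equation}

List the candidates in increasing order of $\tau_i$, breaking ties by $i$. Let
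$h_n$ be the $n$th candidate and $T_n=\tau_{h_n}$. If $|\Gamma|<n$, put $h_n=0$
and $T_n=T$. The part of the list with $\tau_i\le t$ is determined by $\cF_t$.
So $T_1\le T_2\le\cdots$ are stopping times, $\cG_n=\cF_{T_n}$ is a filtration,
and $h_n$ is $\cG_n$-measurable. Put $\delta=\Lambda^{-2}$. On the event
$h_n\ne0$, we have $\pr[h_n\in A\mid\cG_n]\ge p\ge\delta$ and
$\pr[h_n\in B\mid\cG_n]\ge q\ge\delta$, and we define
\[
 a_n=\frac{\delta\,\ind\{h_n\in A\}}{\pr[h_n\in A\mid\cG_n]},\qquad
 b_n=\frac{\delta\,\ind\{h_n\in B\}}{\pr[h_n\in B\mid\cG_n]} .
\]
On the event $h_n=0$, let $a_n=b_n=\delta$. These variables lie in $[0,1]$ and
have conditional mean $\delta$ given $\cG_n$. No coordinate is listed twice, so
the sum in~\eqref{eq:hits} is at most $|A(\omega)\cap B(\omega')|\le\Lambda^2$.

We may therefore apply Lemma~\ref{lma:stream} with $s=\Lambda^2$. Here,
$k=O(\Lambda^6)$ and $r=O(\Lambda^{10}\ln m)$. For large $m$, we have
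$kr\le\Lambda^{17}$ and $J\le5000\ln\Lambda$, so that
\[
 \ln N\le85000(\ln\Lambda)^2\le0.1\ln m .
\]
Hence $\nu\le2m^{0.1}$, which contradicts~\eqref{eq:tight} for large $m$.
\end{proof}

Lemmas~\ref{lma:dyadic} and~\ref{lma:G} show that, for large $m$,
\[
 M_m\le85+16\,|\Theta|^4\sqrt m/\Lambda\le\sqrt m\,e^{-\Omega(\sqrt{\log m})}.
\]
This is the upper bound in Theorem~\ref{thm:maximal}. Theorem~\ref{thm:upper}
now follows from Lemma~\ref{lma:phases}, where small values of $m$ are covered by
$M_m\le m$.

\section{Lower Bound for the \ocg problem}
\label{sec:lower}

\subsection{Description of the Instance}

Let $L\ge2$ be an integer and $K\ge2$ a power of two. Let $\F$ be the field with
$K$ elements, ordered in an arbitrary way. Let $\F'$ be its extension of degree
$L$, identified with $\F^L$ through a basis. We use the complete $K$-ary tree of
depth $L$, whose nodes at depth $\ell$ are the strings in $\F^\ell$, ordered
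lexicographically. The prefix of length $i$ of a node $u$ is denoted $u|i$. An
{\em elder sibling} of a node is a sibling that precedes it. Padding a node $u$
with zeros gives an element $\iota(u)\in\F'$, and $\iota$ is injective on each
level of the tree.

An input is specified by a function $\omega$ that assigns a bit to every node
other than the root.

\medskip
\noindent
{\bf Labels.}
For a non-root node $w$ with elder siblings $w_0,w_1,\dots$ (in order), record
their bits in the polynomial
\[
 S^\omega_w(z)=\sum_{i}\omega(w_i)\,z^i\ \in\ \F'[z],
\]
which has degree less than $K$. For a node $u$ at depth
$\ell\in\{1,\dots,L-1\}$, consider the $\ell$ values
\[
 S^\omega_{u|1}(\iota(u)),\ \dots,\ S^\omega_{u|\ell}(\iota(u))\ \in\ \F'=\F^L .
\]
Together they form a list of $\ell L$ elements of $\F$. Let $P^\omega_u\in\F[z]$
be the polynomial with this list of coefficients; its degree is less than $L^2$.
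Each child $v=(u,\alpha)$ of $u$ receives the symbol
$y^\omega(v)=P^\omega_u(\alpha)$. The {\em label} and the {\em pattern} of a leaf
$t$ are
\[
 h^\omega(t)=\big(y^\omega(t|2),\dots,y^\omega(t|L)\big)\in\F^{L-1},\qquad
 \sigma^\omega(t)=\big(\omega(t|1),\dots,\omega(t|L)\big)\in\{0,1\}^L .
\]

\noindent
{\bf Constraints.}
There is a variable $x_{t,h,\sigma}$ for each leaf $t$, each $h\in\F^{L-1}$ and
each $\sigma\in\{0,1\}^L$. We allow any $m\ge2^LK^{2L-1}$, by adding variables
that appear in no constraint. The leaves arrive in lexicographic order, and leaf
$t$ brings the constraint
\[
 \sum_{\sigma\in\{0,1\}^L}x_{t,h^\omega(t),\sigma}\ge1 .
\]
Thus $d=2^L$.

\medskip
\noindent
{\bf Objective.}
Define the sets of variables
\[
 A(\omega)=\big\{(t,h^\omega(t),\sigma^\omega(t)):t\in\F^L\big\},\qquad
 B(\omega)=\big\{(t,h^\omega(t),\ind-\sigma^\omega(t)):t\in\F^L\big\}.
\]
Let $\mathcal B$ be the family consisting of all the sets $B(\omega)$ and all
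singletons, and let $s=L^{2L}K^3$. We use the monotone norm
\[
 \|x\|=\frac1s\max_{B\in\mathcal B}\sum_{i\in B}|x_i| ,
\]
which does not depend on the input $\omega$.

\subsection{Analysis}

The indicator vector of $A(\omega)$ satisfies all the constraints of input
$\omega$. The next lemma shows that its norm is at most $1$.

\begin{lemma}
\label{lma:intersect}
For all $\omega,\omega'$, we have $|A(\omega)\cap B(\omega')|\le s$.
\end{lemma}
\begin{proof}
Call a leaf $t$ a {\em hit} if $h^\omega(t)=h^{\omega'}(t)$ and the bits of
$\omega$ and $\omega'$ differ at each of $t|1,\dots,t|L$. The size of the
intersection is the number of hits. Suppose there is a hit, and let $t^0$ be the
first one. For any other hit $t$, let $i$ be the least index with
$t|i\ne t^0|i$, and put $w=t|i$. Then $t^0|i$ is an elder sibling of $w$ at which
$\omega$ and $\omega'$ differ, and so
\begin{equation}
\label{eq:differ}
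 S^\omega_w\ne S^{\omega'}_w .
\end{equation}
As $w$ is a sibling of a prefix of $t^0$, there are at most $L(K-1)$
possibilities for $w$. We fix one satisfying~\eqref{eq:differ}, at depth $i$, and
count the hits in its subtree.

Say that a node $v$ in this subtree {\em survives} if $y^\omega$ and
$y^{\omega'}$ agree at every node of the path from $w$ to $v$, other than $w$.
Let $n_\ell$ be the number of survivors at depth $\ell$. Then $n_i=1$, and every
hit in the subtree survives. Consider the nodes $u$ of the subtree at a depth
$\ell$ with $i\le\ell<L$. By~\eqref{eq:differ} and the injectivity of $\iota$,
fewer than $K$ of them satisfy $S^\omega_w(\iota(u))=S^{\omega'}_w(\iota(u))$.
These exceptional nodes have at most $K^2$ children in all. For every other $u$,
the coefficient lists of $P^\omega_u$ and $P^{\omega'}_u$ differ, because
$u|i=w$. The two polynomials then agree at fewer than $L^2$ points, so $u$ has
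fewer than $L^2$ surviving children. Hence
\[
 n_{\ell+1}\le L^2n_\ell+K^2 .
\]
It follows that $n_{\ell+1}+K^2\le L^2(n_\ell+K^2)$, and therefore
$n_L\le2L^{2L-2}K^2$. The total number of hits is at most
$1+L(K-1)\cdot2L^{2L-2}K^2\le2L^{2L-1}K^3\le s$.
\end{proof}

\begin{lemma}
\label{lma:online}
If the bits of $\omega$ are independent and uniform, then the final solution $x$
of any online algorithm satisfies
\[
 \ex\|x\|\ge R,\qquad\text{where}\quad R=\frac{K^{L-3}}{(2L^2)^L}.
\]
\end{lemma}
\begin{proof}
The label of a leaf $t'$ depends only on the bits of the elder siblings of its
prefixes, and every leaf below such a sibling precedes $t'$. So the constraints
up to and including that of leaf $t$ do not depend on the bits at
$t|1,\dots,t|L$. Conditioned on these constraints and on the random choices of
the algorithm, $\sigma^\omega(t)$ is thus uniform on $\{0,1\}^L$.

Just after leaf $t$ is served, the $2^L$ variables of its constraint sum to at
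least $1$. The one that belongs to $B(\omega)$ therefore has expected value at
least $2^{-L}$, and it never decreases. Summing over the $K^L$ leaves gives
$\ex\sum_{i\in B(\omega)}x_i\ge K^L2^{-L}$. Dividing by $s$ proves the lemma.
\end{proof}

By Lemmas~\ref{lma:intersect} and~\ref{lma:online}, every algorithm has
competitive ratio at least $R$ for the objective $\|\cdot\|$. To obtain a smooth
objective, take an even integer $q\ge\log_2(|\mathcal B|+1)$ and let
\begin{equation}
\label{eq:smooth}
 f(x)=\Bigg(1+\sum_{B\in\mathcal B}\Big(\frac1s\sum_{i\in B}x_i\Big)^q\Bigg)^{\beta/q}.
\end{equation}
This is the $\beta$th power of the $\ell_q$ norm of an affine function of $x$. It
is smooth and convex, and on $\R^m_+$ it is non-decreasing, has growth $\beta$,
and satisfies
\[
 \|x\|^\beta\le f(x)\le\big(2\max\{1,\|x\|\}\big)^\beta .
\]
So $\opt\le2^\beta$ for every $\omega$, whereas $\ex f(x)\ge R^\beta$ by Jensen's
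inequality. The competitive ratio is at least $(R/2)^\beta$.

\medskip
\noindent
{\bf Choice of parameters.}
Given $L$ and a large $m$, let $K$ be the largest power of two with
$2^LK^{2L-1}\le m$. Then $K\le m^{1/L}$. Also $2^L(2K)^{2L-1}>m$, which gives
$K^L\ge2^{-3L/2}\sqrt m$. Hence
\[
 \frac R2\ge\sqrt m\cdot\exp\left(-\frac{3\ln m}{L}-O(L\ln L)\right).
\]
Taking $L=\big\lceil\sqrt{\ln m/\ln\ln m}\,\big\rceil$ gives the main bound of
Theorem~\ref{thm:lower}. Taking a constant $L>3/\epsilon$ gives
$R/2\ge m^{1/2-\epsilon}$ for large $m$, with $d=2^L$. This completes the proof
of Theorem~\ref{thm:lower}.

The subroutine of Section~\ref{sec:alg} achieves $\|x\|\le2M_m$ on these inputs,
by Lemmas~\ref{lma:sub} and~\ref{lma:intersect}. So Lemma~\ref{lma:online} yields
$M_m\ge R/2$, the lower bound in Theorem~\ref{thm:maximal}. Moreover, the
constraints of an input have disjoint supports and $A(\omega)$ is an integral
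solution. Reading leaves as unit jobs and variables as machine loads gives the
claim about load balancing made in the introduction.

\medskip
\noindent
{\bf Comparison with the bound of~\cite{ACP14}.}
For objectives with growth $1$, Theorem~1 of~\cite{ACP14} asserts a ratio of
$O(\log(\gamma/c_{\min}))$. Here, $c_{\min}$ is the smallest non-zero constraint
entry, and $\gamma$ is the smallest number with $f(\ind/\gamma)\le\opt$. Consider
\eqref{eq:smooth} with $\beta=1$, for which $c_{\min}=1$. Every feasible solution
has a coordinate of value at least $2^{-L}$, so $\opt^q\ge1+(2^{-L}/s)^q$. On the
other hand, $f(\ind/\gamma)^q\le1+(2K^L/(\gamma s))^q$. Hence
$\gamma\le2^{L+1}K^L\le2m$, and the asserted ratio would be $O(\log m)$, contrary
to Theorem~\ref{thm:lower}. That theorem therefore needs an additional
hypothesis, such as the monotonicity of the gradient used in its proof.

\begin{thebibliography}{99}

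\bibitem{AAABN09}
N.~Alon, B.~Awerbuch, Y.~Azar, N.~Buchbinder, and J.~Naor.
The online set cover problem.
{\em SIAM J. Comput.}, 39(2), 2009.

\bibitem{ABFP13}
Y.~Azar, U.~Bhaskar, L.~Fleischer, and D.~Panigrahi.
Online mixed packing and covering.
In {\em SODA}, 2013.

\bibitem{ABC16}
Y.~Azar, N.~Buchbinder, T-H.~H. Chan, S.~Chen, I.~R. Cohen, A.~Gupta, Z.~Huang,
N.~Kang, V.~Nagarajan, J.~Naor, and D.~Panigrahi.
Online algorithms for covering and packing problems with convex objectives.
In {\em FOCS}, 2016.

\bibitem{ACP14}
Y.~Azar, I.~R. Cohen, and D.~Panigrahi.
Online covering with convex objectives and applications.
arXiv:1412.3507, 2014.

\bibitem{Bou83}
J.~Bourgain.
Some remarks on Banach spaces in which martingale difference sequences are
unconditional.
{\em Ark. Mat.}, 21, 1983.

\bibitem{BN09}
N.~Buchbinder and J.~Naor.
Online primal-dual algorithms for covering and packing.
{\em Math. Oper. Res.}, 34(2), 2009.

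\bibitem{Bur84}
D.~L. Burkholder.
Boundary value problems and sharp inequalities for martingale transforms.
{\em Ann. Probab.}, 12(3), 1984.

\bibitem{CT06}
T.~M. Cover and J.~A. Thomas.
{\em Elements of Information Theory}.
Wiley, second edition, 2006.

\bibitem{FRS18}
D.~J. Foster, A.~Rakhlin, and K.~Sridharan.
Online learning: sufficient statistics and the Burkholder method.
In {\em COLT}, 2018.

\bibitem{GN14}
A.~Gupta and V.~Nagarajan.
Approximating sparse covering integer programs online.
{\em Math. Oper. Res.}, 39(4), 2014.

\bibitem{Kak41}
S.~Kakutani.
A generalization of Brouwer's fixed point theorem.
{\em Duke Math. J.}, 8(3), 1941.

\bibitem{KMPS25}
T.~Kesselheim, M.~Molinaro, K.~Patton, and S.~Singla.
Integral online algorithms for set cover and load balancing with convex
objectives.
In {\em FOCS}, 2025. arXiv:2508.18383.

\bibitem{KMPS26}
T.~Kesselheim, M.~Molinaro, K.~Patton, and S.~Singla.
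Online algorithms via minimax and posterior matching.
arXiv:2608.01616, 2026.

\bibitem{KMS24}
T.~Kesselheim, M.~Molinaro, and S.~Singla.
Supermodular approximation of norms and applications.
In {\em STOC}, 2024. arXiv:2406.15180.

\bibitem{MR95}
R.~Motwani and P.~Raghavan.
{\em Randomized Algorithms}.
Cambridge University Press, 1995.

\bibitem{NS17}
V.~Nagarajan and X.~Shen.
Online covering with sum of $\ell_q$-norm objectives.
In {\em ICALP}, 2017. arXiv:1705.02194.

\bibitem{Qiu12}
Y.~Qiu.
On the UMD constants for a class of iterated $L_p(L_q)$ spaces.
{\em J. Funct. Anal.}, 263(8), 2012.

\bibitem{Tao16}
T.~Tao.
The logarithmically averaged Chowla and Elliott conjectures for two-point
correlations.
{\em Forum Math. Pi}, 4, 2016.

\end{thebibliography}

\end{document}
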